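\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\La}{\varLambda}
\newcommand{\Om}{\varOmega}
\newcommand{\mh}{\mu\mathit{hom}}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title{Legendrian conormals in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

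\begin{abstract}
The Legendrian isotopy class of the unit conormal bundle determines a knot in $\R^3$ up to mirror image. We show that the analogous statement fails in high dimensions, and we prove a replacement. For simply connected submanifolds of codimension at least three in $\R^n$, $n\geq 6$, the conormal is a topological invariant, and it determines the isotopy class of the tubular neighborhood up to finite ambiguity. In codimension two it detects the unknot, and it is a complete invariant, up to mirror image, of odd-dimensional simple knots of determinant one. The rigidity results come from a gluing formula with loop space coefficients.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A closed submanifold $K\subset\R^n$ has a unit conormal bundle $\La_K$, which is a Legendrian submanifold of the cosphere bundle $S^*\R^n$. An isotopy of $K$ induces a Legendrian isotopy of $\La_K$, so Legendrian invariants give invariants of submanifolds in every dimension, see \cite{EE}. For knots in $\R^3$ almost nothing is lost: Shende proved that $\La_K$ determines $K$ up to mirror image \cite{Shende}, and Ekholm--Ng--Shende gave a second proof using holomorphic curves \cite{ENS}.

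This paper is about the corresponding problem in higher dimensions. \emph{Does the Legendrian isotopy class of $\La_K$ determine $K$, and if not, what does it determine?} As far as we know, the earlier results on this problem distinguish particular examples \cite{AspFiber,Okamoto}.

\subsection{Statement of results}

Submanifolds denoted by $K$ are smooth, closed and connected, and $N(K)$ is a closed tubular neighborhood of $K$. We write $\La\simeq\La'$ for Legendrian isotopy. Two submanifolds are \emph{topologically equivalent} if an orientation preserving homeomorphism of $S^n=\R^n\cup\{\infty\}$ takes one to the other.

The first half of the problem has a negative answer.

\begin{thm}\label{thm:flex}
Let $n\geq6$, and let $K,K'\subset\R^n$ be simply connected and of codimension at least three. If they are topologically equivalent, then $\La_K\simeq\La_{K'}$. In particular, all smoothly embedded $m$-spheres in $\R^n$ with $2\leq m\leq n-3$ have Legendrian isotopic conormals.
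\end{thm}

Thus infinitely many non-isotopic knots share one conormal, see Example~\ref{ex:haefliger}. The reason is that $\La_K$ depends only on the isotopy class of $N(K)$. Our main result says that, up to a finite ambiguity, no further information is lost.

\begin{thm}\label{thm:finite}
Let $n\geq6$, and let $K\subset\R^n$ be simply connected and of codimension different from two. As $K'$ ranges over all submanifolds with $\La_{K'}\simeq\La_K$, the neighborhoods $N(K')$ fall into finitely many smooth isotopy classes.
\end{thm}

If the rational Pontryagin classes vanish, as they do for products of spheres, the two theorems combine into a statement about the submanifolds themselves.

\begin{cor}\label{cor:top}
Consider the simply connected submanifolds of $\R^n$ of dimension at least five and codimension at least three whose rational Pontryagin classes vanish. Then $K\mapsto\La_K$ induces a finite-to-one map from topological equivalence classes to Legendrian isotopy classes.
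\end{cor}

Codimension two behaves differently. An \emph{$m$-knot} is a submanifold of $\R^{m+2}$ homeomorphic to $S^m$. A $(2q-1)$-knot with exterior $E\subset S^{2q+1}$ is \emph{simple} if $\pi_j(E)\cong\pi_j(S^1)$ for $j<q$. Its \emph{determinant} is $|\Delta(-1)|$, where $\Delta$ is the Alexander polynomial in degree $q$.

\begin{thm}\label{thm:codim2}
Let $m\geq3$, and let $K,K'$ be $m$-knots with $\La_K\simeq\La_{K'}$.
\begin{enumerate}
\item If $K$ is the unknot, then so is $K'$.
\item If $m$ is odd and $K$ is simple of determinant one, then $K'$ is isotopic to $K$ or to its mirror image.
\end{enumerate}
\end{thm}

\subsection{Construction and method of proof}

We use loop space coefficients, as in Asplund's tangle contact homology \cite{AspTangle}. There the ambient space is cut along a hypersurface, and the invariant of a conormal, taken with loop space coefficients, is assembled from the two sides and the cutting locus.

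We cut along $M=\partial N(K)$, which divides $S^n$ into $N=N(K)$ and the exterior $E$. For this cut the terms of the gluing formula are the dg-algebras in the diagram
\begin{equation}\label{eq:span}
C_*(\Om N)\longleftarrow C_*(\Om M)\longrightarrow C_*(\Om E).
\end{equation}
We prove that a Legendrian isotopy preserves this whole diagram, with integer coefficients. We then show that \eqref{eq:span} determines the homotopy type of $N\leftarrow M\to E$ up to finite ambiguity. Finally, surgery theory converts this homotopy type into an isotopy class.

We state the gluing formula for microlocal sheaves, which model the partially wrapped Fukaya category \cite{GPS}. No result about holomorphic curves is used.

\subsection{Future directions}

Two questions remain open. We do not know whether the finite ambiguity in Theorem~\ref{thm:finite} ever occurs. We also do not know whether the conormal determines every $m$-knot up to mirror image. For general submanifolds of codimension two it does not, see Example~\ref{ex:exotic}.

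\subsection{Related work}

Asplund used loop space chains and the Alexander invariant to distinguish the conormals of certain high-dimensional knots from that of the unknot, after adding a cosphere fiber \cite{AspFiber}. Okamoto found submanifolds of high codimension whose conormals have the same classical invariants but are not Legendrian isotopic \cite{Okamoto}. Recent work in $\R^3$ treats loops of knots \cite{OP} and embedded tori \cite{Poppr}.

Several of our steps adapt known arguments. Separating the two sides by supports and orthogonality comes from Shende \cite{Shende}. Lemma~\ref{lma:rational} is a relative version of a theorem of Campos--Petersen--Robert-Nicoud--Wierstra \cite{CPRW}, and it uses their Poincar\'e--Birkhoff--Witt splitting. Section~\ref{sec:integral} follows Sullivan's approach to finiteness \cite{Sullivan}. The topology behind Theorem~\ref{thm:flex} is classical (for spheres compare \cite{HLS}), but we have not seen its consequence for conormals recorded.

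\subsection*{Outline}

Section~\ref{sec:gluing} proves the gluing formula and the invariance of \eqref{eq:span}. Section~\ref{sec:homotopy} passes from loop space algebras to homotopy types. Section~\ref{sec:isotopy} proves Theorems~\ref{thm:flex} and~\ref{thm:finite} and Corollary~\ref{cor:top}. Section~\ref{sec:two} treats codimension two, and Section~\ref{sec:examples} contains examples.

\section{A gluing formula and its invariance}\label{sec:gluing}

We work in the dg derived category of sheaves of abelian groups, and all functors are derived. We use the conventions of \cite{KS}; see \cite{Guillermou} for unbounded complexes. For a Legendrian $\La\subset S^*Y$, let $\Sh_\La(Y)$ be the category of sheaves whose microsupport away from the zero section lies in the cone over $\La$. Let $\Loc(Y)$ be the category of sheaves with locally constant cohomology.

\subsection{The gluing formula}

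\begin{dfn}[Domain]
A \emph{domain} is a compact connected smooth $n$-manifold $N\subset\R^n$ with connected boundary $M$. Its \emph{exterior} is $E=S^n\setminus\Int N$. We let $\La_N\subset S^*\R^n$ be the inward unit conormal of $M$, and identify it with $M$.
\end{dfn}

The exterior of a domain is connected. If $K$ has codimension at least two, then $N(K)$ is a domain, and the geodesic flow for a small negative time gives
\begin{equation}\label{eq:tube}
\La_K\simeq\La_{N(K)}.
\end{equation}

Let $i\colon N\to S^n$ and $j\colon\Int E\to S^n$ be the inclusions. We identify $\Loc(\Int E)$ with $\Loc(E)$, and write $\Z_N=i_*\Z$.

\begin{lma}\label{lma:gluing}
The category $\Sh_{\La_N}(S^n)$ consists of the sheaves $F$ for which $\mathcal A=i^*F$ and $\mathcal B=j^*F$ are locally constant. It is equivalent to the category of triples
\[
\bigl(\mathcal A\in\Loc(N),\ \mathcal B\in\Loc(E),\ \mathcal A|_M\to\mathcal B|_M\bigr).
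\]
The functor $\mu(F):=\mh(\Z_N,F)|_{\La_N}$ takes such a triple to the fiber of $\mathcal A|_M\to\mathcal B|_M$. In particular
\begin{equation}\label{eq:mu}
\mu(i_*\mathcal A)=\mathcal A|_M,\qquad \mu(j_!\mathcal B)=\mathcal B|_M[-1].
\end{equation}
\end{lma}

\begin{proof}
Away from $M$ the microsupport condition means that $F$ is locally constant. Near a point of $M$ choose coordinates with $N=\{x_1\geq0\}$. By \cite[Proposition 5.4.5]{KS} the condition forces $F$ to be pulled back from the $x_1$-axis. On that axis it says that $F$ is constant on both open half-lines, and that the stalk at $0$ maps isomorphically to the stalks on the positive side. This proves the first claim.

A sheaf is determined by $i^*F$, $j^*F$ and the map $i^*F\to i^*j_*j^*F$. Since $i^*j_*\mathcal B$ is the pushforward of $\mathcal B|_M$ to $N$, this gives the description by triples.

The map $\Z_N\to\Z_M$ is a microlocal isomorphism along $\La_N$. Hence $\mu(F)$ is the inward half of the microlocalization of $F$ along $M$, which is $(\varGamma_NF)|_M$, see \cite[Sections 4.3 and 4.4]{KS}. The last claim now follows from the triangle $\varGamma_NF\to F\to j_*j^*F$.
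\end{proof}

\begin{rmk}
Equivalently, $\Sh_{\La_N}(S^n)$ is the category of modules over a triangular dg-algebra. Its diagonal entries are $C_*(\Om N)$ and $C_*(\Om E)$, and its remaining entry is their tensor product over $C_*(\Om M)$. That entry plays the role of the mixed words in the gluing formula of \cite{AspTangle}.
\end{rmk}

\subsection{Invariance of the terms}

\begin{thm}\label{thm:invariance}
Let $N,N'$ be domains, and let $f\colon M\to M'$ be the diffeomorphism induced by a parametrized Legendrian isotopy from $\La_N$ to $\La_{N'}$.
\begin{enumerate}
\item There are equivalences of dg-categories
\[
\varPhi_N\colon\Loc(N)\to\Loc(N'),\qquad\varPhi_E\colon\Loc(E)\to\Loc(E')
\]
which commute with restriction to the boundary, where $\Loc(M)$ is identified with $\Loc(M')$ by $f_*$.
\item There are equivalences $C_*(\Om N)\simeq C_*(\Om N')$ and $C_*(\Om E)\simeq C_*(\Om E')$ of dg-algebras under $C_*(\Om M)$.
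\end{enumerate}
\end{thm}

\begin{proof}
(1) Extend the isotopy to a compactly supported contact isotopy $\varphi_t$ of $S^*\R^n$, and then by the identity to $S^*S^n$. Let $t$ range over an open interval $I\supset[0,1]$, and arrange that $\varphi_t$ is stationary near $t=0$ and $t=1$. The trace of $\La_N$ lifts to a Legendrian
\[
\widehat\La\subset S^*(S^n\times I),\qquad\widehat\La\cong M\times I.
\]
By the theorem of Guillermou--Kashiwara--Schapira \cite[Proposition 3.12]{GKS}, restriction to each slice is an equivalence
\[
\Sh_{\widehat\La}(S^n\times I)\longrightarrow\Sh_{\varphi_t(\La_N)}(S^n),\qquad F\longmapsto F_t.
\]
Let $\varPhi$ be the resulting equivalence $F_0\mapsto F_1$.

Every $F$ is locally constant near $\{\infty\}\times[0,1]$, so $\varPhi$ preserves the stalk at $\infty$. As $E$ is connected, $i_*\Loc(N)$ consists of exactly the objects whose stalk at $\infty$ vanishes. Hence $\varPhi$ restricts to an equivalence $\varPhi_N$.

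By adjunction, the left orthogonal of $i_*\Loc(N)$ consists of the objects killed by $i^*$, so it equals $j_!\Loc(E)$. Hence $\varPhi$ also restricts to an equivalence $\varPhi_E$. Moreover $\varPhi$ preserves the constant sheaf $\Z$, and with it the semi-orthogonal decomposition $j_!\Z\to\Z\to\Z_N$ of that sheaf. Thus $\varPhi(\Z_N)=\Z_{N'}$.

Let $P\in\Sh_{\widehat\La}(S^n\times I)$ be the object with $P_0=\Z_N$ and $P_1=\Z_{N'}$. Away from the zero section, $\mh(P,F)$ is supported on the cone over $\widehat\La$. This cone is a smooth Lagrangian, so by \cite[Corollary 6.4.3]{KS} the microsupport of $\mh(P,F)$ lies in its conormal bundle. Therefore $\mh(P,F)|_{\widehat\La}$ is locally constant on $M\times I$.

Near $t=0$ and $t=1$ the sheaves $P$ and $F$ are pulled back from $S^n$. So this local system restricts to $\mu(F_0)$ and $\mu(F_1)$ at the two ends. We obtain an equivalence of functors $\mu\circ\varPhi\simeq f_*\circ\mu$, and (1) follows from \eqref{eq:mu}.

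(2) Fix a base point $x\in M$, and let $X$ be one of $M$, $N$ and $E$. The stalk at $x$ is corepresented by an object of $\Loc(X)$ whose endomorphism algebra is $C_*(\Om X)$. The left adjoint of the restriction $\Loc(X)\to\Loc(M)$ preserves these objects, and it induces the natural map $C_*(\Om M)\to C_*(\Om X)$. So (2) follows from (1) by passing to left adjoints.
\end{proof}

\section{From loop space algebras to homotopy types}\label{sec:homotopy}

In this section $M$ is a simply connected finite complex. An \emph{extension} of $M$ is a finite relative CW complex $(X,M)$ whose cells have dimension at least three. All maps and homotopies are under $M$, and $X_\Q$ denotes the rationalization of $X$. Our goal is the following.

\begin{thm}\label{thm:homotopy}
Let $X_1,X_2,\ldots$ be extensions of $M$ such that the dg-algebras $C_*(\Om X_i;\Z)$ are all equivalent under $C_*(\Om M;\Z)$. Then infinitely many of the $X_i$ are homotopy equivalent to each other under $M$.
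\end{thm}

\subsection{Rational homotopy types}

The algebra $C_*(\Om X)$ is canonically augmented by its projection to $H_0=\Z$, and its bar construction computes $C_*(X)$. So an equivalence $C_*(\Om X)\simeq C_*(\Om X')$ under $C_*(\Om M)$ induces an isomorphism
\[
\psi\colon H_*(X,M;\Z)\longrightarrow H_*(X',M;\Z).
\]

\begin{lma}\label{lma:rational}
In this situation there is a homotopy equivalence $X_\Q\to X'_\Q$ under $M$ which induces $\psi\otimes\Q$.
\end{lma}

\begin{proof}
We use Quillen's equivalence between simply connected rational spaces and positively graded dg Lie algebras. Under it $C_*(\Om X;\Q)$ corresponds naturally to the enveloping algebra \cite{Quillen,FHT}.

Choose a minimal model $\LL(W)$ of $M$, where $\LL$ denotes the free graded Lie algebra. Extend it to relative minimal models $(\LL(W\oplus V),d)$ of $X$ and $(\LL(W\oplus V'),d')$ of $X'$. Here $V=H_{*+1}(X,M;\Q)$ and $V'=H_{*+1}(X',M;\Q)$. All three generating spaces are finite-dimensional and positively graded.

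The enveloping algebras are semi-free extensions of the tensor algebra $T(W)$. So the given equivalence is represented by a dg-algebra map
\[
\phi\colon T(W\oplus V)\longrightarrow T(W\oplus V')
\]
which is the identity on $W$. Its linear part induces $\psi\otimes\Q$ modulo $W$, and is therefore invertible. Use the linear part to identify the two free Lie algebras with one Lie algebra $L$, and put $T=UL$. Now $\phi-1$ strictly increases word length, and $d'=\phi d\phi^{-1}$. It suffices to find an automorphism of $L$ which fixes $W$, has linear part the identity, and conjugates $d$ to $d'$.

By the Poincar\'e--Birkhoff--Witt theorem $T=L\oplus J$, where $J$ is the sum of the symmetrized powers of $L$ other than the first. This splitting respects word length. Every derivation of $L$, inner or not, extends to a derivation of $T$ which preserves $J$.

The derivations of $T$ which vanish on $W$ split as $\mathfrak g\oplus\mathfrak k$, where $\mathfrak g$ consists of those sending $V$ to $L$ and $\mathfrak k$ of those sending $V$ to $J$. Since $[L,J]\subset J$, every element of $\mathfrak k$ sends all of $L$ to $J$.

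The degree zero derivations which increase word length form a nilpotent Lie algebra. By induction on word length we can therefore write $\phi=e^ke^g$, where $k\in\mathfrak k$ and $g\in\mathfrak g$ have degree zero and increase word length. Put $d''=e^gde^{-g}$. This is a differential on $L$ which agrees with $d$ and $d'$ on $W$. From $d'=e^kd''e^{-k}$ we get
\begin{equation}\label{eq:gauge}
d'-d''=\sum_{r\geq0}\frac{(\ad k)^r}{(r+1)!}\,[k,d''].
\end{equation}

The left side lies in $\mathfrak g$. On the other hand $[k,d'']\in\mathfrak k$, because $k(L)\subset J$, $d''(J)\subset J$ and $d''(W)\subset\LL(W)$. Suppose that $[k,d'']\neq0$. Its component of lowest word length is then also the lowest component of the right side of \eqref{eq:gauge}. That component lies in $\mathfrak g\cap\mathfrak k=0$, which is a contradiction. Hence $d'=d''$, and $e^g$ is the required automorphism.
\end{proof}

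\subsection{Integral homotopy types}\label{sec:integral}

Let $X^k$ be the relative $k$-skeleton of an extension, so that $X^2=M$. Let $C$ be the relative cellular chain complex. Then $C_k=\pi_k(X^k,X^{k-1})$, and the $k$-cells are attached by the boundary homomorphism
\[
\alpha\colon C_k\longrightarrow\pi_{k-1}(X^{k-1}).
\]

\begin{dfn}[Special equivalence]
Suppose that the chain complexes of two extensions $X,X'$ are both identified with $C$. A homotopy equivalence $X\to X'$ or $X_\Q\to X'_\Q$ is \emph{special} if it induces the identity on $H_*(C\otimes\Q)$.
\end{dfn}

We use three standard facts.
\begin{enumerate}
\item[(a)] A special rational equivalence can be deformed to preserve the rationalized skeleta and to induce the identity on $C\otimes\Q$. Indeed, a cellular approximation induces a map which is chain homotopic to the identity. The chain homotopy can be realized cell by cell, because $C_k\otimes\Q=\pi_k(X_\Q^k,X_\Q^{k-1})$. After this deformation the restrictions to the skeleta are special, and they intertwine the rationalized attaching homomorphisms.
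\item[(b)] A special equivalence $g\colon X^{k-1}\to X'^{\,k-1}$ with $g\alpha=\alpha'$ extends to a special equivalence of the $k$-skeleta which induces the identity on $C_k$.
\item[(c)] The group of special self-equivalences of $X_\Q$ acts \emph{unipotently} on each $\pi_j(X_\Q)$, meaning that it preserves a full flag and acts trivially on its quotients. It acts unipotently on $H_*(X;\Q)$ by the exact sequence of the pair. The claim then follows from Quillen's spectral sequence, which runs from the free Lie algebra on shifted reduced homology to rational homotopy \cite{Quillen}.
\end{enumerate}

\begin{lma}\label{lma:powers}
Let $Y$ be an extension. Every special self-equivalence $u$ of $Y_\Q$ has a positive power which is homotopic to the rationalization of a special self-equivalence of $Y$.
\end{lma}

\begin{proof}
We use induction on the top dimension $k$ of the cells. There is nothing to prove if $Y=M$. Put $Z=Y^{k-1}$ and deform $u$ as in (a). By induction and homotopy extension, after replacing $u$ by a power we may assume that $u|_{Z_\Q}=g_\Q$ for a special self-equivalence $g$ of $Z$.

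Let $\alpha$ be the attaching homomorphism of the $k$-cells. All the $g^r\alpha$ agree with $\alpha$ rationally. The torsion subgroup of $\Hom(C_k,\pi_{k-1}Z)$ is finite, so after taking another power we have $g\alpha=\alpha$. Extend $g$ over $Y$ by (b).

For $\delta\in\Hom(C_k,\pi_kZ)\otimes\Q$, let $v_\delta$ be the self-map of $Y_\Q$ obtained by changing the identity by $\delta$ on the $k$-cells. Comparing difference cochains gives
\[
v_\delta v_{\delta'}\simeq v_{\delta+\delta'},\qquad g_\Q v_\delta\simeq v_{g\delta}\,g_\Q.
\]
The maps $u$ and $g_\Q$ agree on $Z_\Q$ and on $C_k\otimes\Q$. So their difference cochain takes values in the image of $\pi_k(Z_\Q)$, and $u\simeq v_\delta g_\Q$ for some $\delta$. It follows that $u^s\simeq v_{\delta_s}g_\Q^s$, where
\[
\delta_s=\delta+g\delta+\cdots+g^{s-1}\delta=\sum_{r\geq0}\binom{s}{r+1}(g-1)^r\delta.
\]
By (c) the number of non-zero terms in the last sum is bounded independently of $s$. For sufficiently divisible $s$ the element $\delta_s$ therefore comes from $\Hom(C_k,\pi_kZ)$. Then $v_{\delta_s}$ is the rationalization of a special self-equivalence of $Y$, and so is $u^s$.
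\end{proof}

\begin{lma}\label{lma:orbits}
Let a group $U$ act unipotently on a finite-dimensional rational vector space $V$. Let $\varGamma\subset U$ be a subgroup which preserves a lattice in $V$ and contains a positive power of every element of $U$. Then the lattice points in any one $U$-orbit form finitely many $\varGamma$-orbits.
\end{lma}

\begin{proof}
We use induction on $\dim V$. Choose a line $V_0\subset V$ fixed pointwise by $U$. By the induction hypothesis for $V/V_0$, it suffices to treat the points lying over a single $\bar v\in V/V_0$.

Those points are related by the stabilizer $U'$ of $\bar v$, which acts by translations on the affine line over $\bar v$. If this action is trivial, there is at most one such point. Otherwise some element of $U'\cap\varGamma$ acts by a non-zero translation, and it has finitely many orbits on the lattice points of the line.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:homotopy}]
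Decompose $H_*(X_1,M;\Z)$ into cyclic groups, and transport the decomposition to each $X_i$ by the isomorphism $\psi$. Replace $X_i$ by the corresponding minimal cell structure relative to $M$. This has one cell for each cyclic summand and one further cell for each finite summand; the construction of \cite[Proposition 4C.1]{Hatcher} applies without change to pairs. All the $X_i$ now have the same chain complex $C$. By Lemma~\ref{lma:rational}, any two of them are related by a special rational equivalence.

We show by induction on $k$ that, after passing to a subsequence, all the $X_i^k$ are related by special integral equivalences. This is clear for $k=2$. Suppose we have special equivalences $h_i\colon X_i^k\to Y$, where $Y$ is one of these skeleta. Let $\alpha_i$ attach the $(k+1)$-cells of $X_i$, and consider
\[
h_i\alpha_i\in A:=\Hom(C_{k+1},\pi_kY).
\]
The abelian group $A$ is finitely generated.

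Let $U$ be the group of homotopy classes of special self-equivalences of $Y_\Q$. Let $\varGamma$ be the subgroup of those which come from self-equivalences of $Y$. By (a), the images of the $h_i\alpha_i$ in $A\otimes\Q$ lie in one $U$-orbit. By (c) and Lemmas~\ref{lma:powers} and~\ref{lma:orbits}, infinitely many of them lie in one $\varGamma$-orbit.

After changing the $h_i$ we may thus assume that infinitely many $h_i\alpha_i$ agree modulo torsion. Infinitely many of these are equal in $A$, and (b) completes the induction step. The theorem follows because $C$ is bounded.
\end{proof}

\section{Isotopy classes of tubular neighborhoods}\label{sec:isotopy}

Let $N$ be a domain whose boundary $M$ is simply connected. By van Kampen's theorem $N$ and $E$ are simply connected. By excision $H_j(N,M)\cong\widetilde H_{j-1}(E)$ for $j<n$, and likewise with $N$ and $E$ interchanged. So both pairs $(N,M)$ and $(E,M)$ are $2$-connected, and they are homotopy equivalent under $M$ to extensions of $M$.

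\begin{lma}\label{lma:splitting}
Let $n\geq6$, and let $N,N'\subset\R^n$ be domains with simply connected boundaries. Suppose that a map $h\colon S^n\to S^n$ of degree one restricts to homotopy equivalences $N\to N'$, $M\to M'$ and $E\to E'$. Then $N$ and $N'$ are smoothly isotopic in $\R^n$.
\end{lma}

\begin{proof}
We use the relative form of Browder's splitting theorem \cite{Browder}, \cite[Section 12A]{Wall}. Let a compact manifold $Y$ be divided into two simply connected pieces by a simply connected proper hypersurface of dimension at least six. A map to $Y$ is \emph{split} if it is transverse to the hypersurface and is a homotopy equivalence over the hypersurface and over each piece. The theorem says that a homotopy equivalence of manifolds with target $Y$ which is split on the boundary is homotopic, relative to the boundary, to a split map.

Using collars, make $h$ transverse to $M'$ with $h^{-1}(M')=M$. A homotopy from $h$ to the identity gives a self-equivalence of $S^n\times[0,1]$ which is split on the boundary with respect to $M'\times[0,1]$. Deform it to a split map.

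The preimage of $M'\times[0,1]$ is now a simply connected $h$-cobordism of dimension $n$ from $M$ to $M'$. Its two sides are relative $h$-cobordisms from $N$ to $N'$ and from $E$ to $E'$. Apply the $h$-cobordism theorem first to the hypersurface and then to the two sides. This gives an orientation preserving diffeomorphism of $S^n$ which takes $N$ to $N'$.

After an isotopy supported in $\Int E'$, this diffeomorphism fixes $\infty$. Every orientation preserving diffeomorphism of $\R^n$ is isotopic to the identity, which finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flex}]
Let $h$ be an orientation preserving homeomorphism of $S^n$ with $h(K)=K'$. Put $N=N(K)$, and choose $N'=N(K')$ inside the interior of $h(N)$. The sphere bundles $M$ and $M'$ are simply connected, since the codimension is at least three.

Let $W=h(N)\setminus\Int N'$. Both $h(M)$ and $W$ are deformation retracts of $h(N)\setminus K'$, so $h(M)\to W$ is a homotopy equivalence. By Lefschetz duality so is $M'\to W$. Hence the two diagrams
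\[
h(N)\leftarrow h(M)\to h(E),\qquad N'\leftarrow M'\to E'
\]
both include into $h(N)\leftarrow W\to E'$ by homotopy equivalences. These inclusions commute with the maps to $S^n$. We obtain a map of degree one as in Lemma~\ref{lma:splitting}, so $N$ and $N'$ are smoothly isotopic. Now \eqref{eq:tube} gives $\La_K\simeq\La_{K'}$.

For the last statement, recall Stallings's theorem that a locally flat sphere of codimension at least three in $S^n$, $n\geq5$, is topologically unknotted \cite{Stallings}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
We first claim that there is no infinite sequence of pairwise non-isotopic domains $N_1,N_2,\ldots$ with simply connected boundaries and $\La_{N_i}\simeq\La_{N_1}$.

Suppose there is one. Use the Legendrian isotopies to identify every $\partial N_i$ with $M=\partial N_1$. After passing to a subsequence, all the $N_i$ induce the same boundary orientation on $M$. By Theorem~\ref{thm:invariance}(2) we can apply Theorem~\ref{thm:homotopy}, first to the $N_i$ and then to the exteriors $E_i$ of the resulting subsequence.

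We find $i\neq j$ and homotopy equivalences $N_i\to N_j$ and $E_i\to E_j$ under $M$. They glue to a self-map of $S^n$, which has degree one by our choice of orientations. Lemma~\ref{lma:splitting} shows that $N_i$ and $N_j$ are isotopic. This contradiction proves the claim.

Let $K$ have codimension at least three. Then $\La_K$ is connected and simply connected. So any $K'$ with $\La_{K'}\simeq\La_K$ has codimension at least two, and $N(K')$ is a domain with simply connected boundary. The theorem follows from the claim and \eqref{eq:tube}.

Let $K$ have codimension one. Then $\La_K$ consists of two copies of $K$. So every $K'$ is a simply connected hypersurface, and it bounds a domain $N'$. The Legendrian $\La_{N'}$ is isotopic to one of the two components of $\La_K$, and the claim applies to each of the two cases.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:top}]
The map is well defined by Theorem~\ref{thm:flex}. Suppose that $K_1,K_2,\ldots$ are pairwise topologically inequivalent and have isotopic conormals. By Theorem~\ref{thm: finite} we may assume that they have a common tubular neighborhood $N$.

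The homotopy equivalences $K_i\to N\to K_1$ define elements of the PL structure set of $K_1$. Since $K_1$ is simply connected and of dimension at least five, this set injects into $[K_1,G/PL]$ \cite[Chapter 10]{Wall}. An element of the latter is determined up to finite ambiguity by rational Pontryagin classes, and these vanish. So for some $i\neq j$ there is a PL homeomorphism $K_i\to K_j$ under which the two inclusions into $N$ are homotopic.

The homotopy gives a homotopy equivalence $K_i\times[0,1]\to N\times[0,1]$ which is an embedding at both ends. By the Browder--Casson--Haefliger--Sullivan--Wall embedding theorem \cite[Chapter 11]{Wall}, in codimension at least three such a map is homotopic to a PL embedding relative to the ends. In this codimension concordance implies ambient PL isotopy \cite{Hudson}. Hence $K_i$ and $K_j$ are topologically equivalent, which is a contradiction.
\end{proof}

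\section{Unknot detection and simple knots}\label{sec:two}

Let $K,K'$ be $m$-knots with $m\geq3$ and $\La_K\simeq\La_{K'}$. Then $M\cong K\times S^1$, and $\pi_1M=\Z$ is generated by a meridian. Orient the meridians so that the diffeomorphism $f$ of Theorem~\ref{thm:invariance} matches them.

\begin{lma}\label{lma:simple}
Let $q\geq2$. If $\pi_j(E)\cong\pi_j(S^1)$ for all $j<q$, then the same holds for $E'$.
\end{lma}

\begin{proof}
Theorem~\ref{thm:invariance} gives $H_*(\Om E)\cong H_*(\Om E')$ under $H_*(\Om M)$. In degree zero this shows that $\Z[\pi_1M']\to\Z[\pi_1E']$ is an isomorphism, so $\pi_1E'=\Z$. It also shows that $H_j(\Om E')=0$ for $0<j<q-1$. Now apply the Hurewicz theorem to a component of $\Om E'$.
\end{proof}

Assume next that $m=2q-1$ and that $K$ is simple. Then $K'$ is simple as well. Let $S=\Z[t^{\pm1},(1+t)^{-1}]$, with the involution $\bar t=t^{-1}$, and let $Q=\Q(t)$.

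\begin{lma}\label{lma:blanchfield}
After tensoring with $S$, the Blanchfield pairing of $K'$ is isometric to that of $K$ or to its negative.
\end{lma}

\begin{proof}
For an $S$-module $P$ and a unit $v\in S$, let $P_v$ be the local system with fiber $P$ and meridional monodromy $v$. Put $H=H^{q+1}(E;S_t)$.

The cohomology $H^*(M;S_t)$ is concentrated in degrees $1$ and $2q$, so $H\cong H^{q+1}(E,M;S_t)$. Since $H^*(E;Q_t)=0$, the Bockstein map $\beta\colon H^q(E;(Q/S)_t)\to H$ is an isomorphism. Under Poincar\'e duality the localized Blanchfield pairing is
\[
(x,y)\longmapsto\beta^{-1}x\smile\bar y\ \in\ H^{2q+1}(E,M;Q/S)\cong H^{2q}(M;Q/S)\cong Q/S.
\]

The equivalence $\varPhi_E$ need not preserve tensor products, so we rewrite this cup product as a composition. The unit $u=1+t^{-1}$ satisfies $\bar u=tu$. Write $\Ext_{E,M}$ for the cohomology of the fiber of the restriction map on morphism complexes. Then
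\[
H=\Ext^{q+1}_{E,M}(S_u,S_{\bar u}),\qquad
\bar y\in\Ext^{q+1}_{E,M}(S_{\bar u},S_u),\qquad
\beta^{-1}x\in\Ext^q_E(S_u,(Q/S)_{\bar u}),
\]
and the pairing is the composition $\beta^{-1}x\circ\bar y$.

Extend $\varPhi_E$ to local systems of $S$-modules by extension of scalars. The extended functor commutes with the involution and with restriction to the boundary. Since $\pi_1M'\to\pi_1E'$ is an isomorphism, the identification $\varPhi_E(P_v)|_{M'}\cong P_v|_{M'}$ extends uniquely over $E'$. By uniqueness, this extension is natural in $P$ and compatible with the involution.

Thus $\varPhi_E$ gives an $S$-linear isomorphism $H\to H'$ which respects $\beta$, conjugation and composition. On $H^{2q}(M;Q/S)$ it acts by $f_*$, which is multiplication by $\pm1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:codim2}]
(1) By Lemma~\ref{lma:simple} the exterior $E'$ is homotopy equivalent to a circle. For $m\geq3$ this characterizes the unknot \cite{Levine65,Levine70}.

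(2) The Alexander module of $K$ is annihilated by $\Delta$, and $\Delta\equiv\pm1$ modulo $1+t$. So $1+t$ acts invertibly on it.

By Poincar\'e duality this module is $\Ext_E^{q+1}(\Z,\Z[t^{\pm1}]_t)$. As in the last proof, $\varPhi_E$ preserves the two local systems involved, so $K'$ has an isomorphic Alexander module. Tensoring with $S$ therefore changes neither of the two Blanchfield pairings.

By Lemma~\ref{lma:blanchfield}, the pairing of $K'$ is that of $K$ or that of its mirror image, suitably oriented. For $q\geq2$, simple $(2q-1)$-knots are classified up to isotopy by their Blanchfield pairings \cite{Levine70,Trotter,Kearton}.
\end{proof}

\section{Examples}\label{sec:examples}

\begin{ex}[Haefliger knots]\label{ex:haefliger}
There are infinitely many smooth isotopy classes of embeddings $S^3\to\R^6$ \cite{Haefliger}. The mapping class group of $S^3$ is finite, so their images fall into infinitely many isotopy classes, even up to mirror image. By Theorem~\ref{thm:flex} their conormals are all Legendrian isotopic. Hence no Legendrian isotopy invariant of the conormal detects any of these knots.
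\end{ex}

\begin{ex}[Exotic four-manifolds in $\R^6$]\label{ex:exotic}
Let $K$ be a connected sum of a large odd number of copies of $S^2\times S^2$, embedded in $\R^5\subset\R^6$. There are infinitely many pairwise non-diffeomorphic manifolds $K'$ homeomorphic to $K$ \cite{Park}. Each is joined to $K$ by a smooth $h$-cobordism $W$ \cite{Wall4}.

The relative $h$-cobordism theorem in dimension six gives
\[
K\times D^2\cong W\times[0,1]\cong K'\times D^2.
\]
So $N(K)$ is also a tubular neighborhood of a copy of $K'$, and $\La_K\simeq\La_{K'}$ by \eqref{eq:tube}. Thus even in codimension two the conormal need not determine the diffeomorphism type of the submanifold.
\end{ex}

\begin{ex}[Brieskorn knots]
Let $a,b>1$ be odd and coprime, and let $q\geq2$. The link of the singularity
\[
z_0^a+z_1^b+z_2^2+\cdots+z_q^2=0
\]
is a simple $(2q-1)$-knot. Its Alexander polynomial is that of the $(a,b)$ torus knot evaluated at $\pm t$, so its determinant is one. By Theorem~\ref{thm:codim2}, its conormal determines it among all $(2q-1)$-knots, up to mirror image.
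\end{ex}

\end{document}
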